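\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,esint}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\E}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\cL}{\mathcal L}
\newcommand{\cE}{\mathcal E}
\newcommand{\cH}{\mathcal H}
\newcommand{\X}{\mathcal X}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator*{\osc}{osc}
\DeclareMathOperator{\dist}{dist}

\begin{document}
\title{Large scale regularity for nonlocal equations in random media}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We develop a large scale regularity theory for nonlocal equations whose coefficients are measurable and random, with a finite range of dependence. We prove interior Lipschitz estimates for nonlinear equations. For linear equations we prove boundary $C^s$ estimates, a Hopf lemma and two-sided Green function bounds. The estimates hold above a random scale with tail $\exp(-t^\sigma)$, for any $\sigma$ below the dimension. They are uniform as $s\to1$, and the regularity estimates extend to radially decreasing L\'evy kernels with a lower scaling property. The proofs use neither correctors nor a homogenized operator.
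\end{abstract}
\maketitle

\section{Introduction}

Solutions of second-order elliptic equations with oscillating coefficients are more regular on large scales than the coefficients suggest. In periodic media this was discovered by Avellaneda and Lin \cite{AL87}. Armstrong and Smart \cite{AS16} extended the Lipschitz estimate to nonlinear equations in random media, where it holds above a random minimal scale with optimal tails. Together with the work of Gloria, Neukamm and Otto \cite{GNO20}, their estimate became a basic tool of quantitative stochastic homogenization; see \cite{AKM19}, and \cite{BFJR26} for estimates at the boundary.

A nonlocal version of the Avellaneda--Lin theorem was obtained only recently, by Kim, Nowak and Weidner \cite{KNW26}. They treat linear operators of a fixed order $2s$ with periodic H\"older continuous coefficients. In random media several convergence results are known, but we are not aware of any regularity estimate beyond a small H\"older exponent. In this paper we prove the nonlocal counterpart of the Armstrong--Smart estimate, together with sharp upper and lower bounds at the boundary, in a form that does not depend on the order of the operator.

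\subsection{Interior regularity for nonlinear equations}
Let $n\ge1$ and let $\nu\ge0$ be a radial and radially nonincreasing function on $\R^n$. We set
\[
h(r):=\int_{\R^n}\min\{1,|z|^2/r^2\}\,\nu(z)\,dz,\qquad V(r):=h(r)^{-1/2}.
\]
We assume that $0<h<\infty$ and that, for some $\beta\in(0,2)$ and $\Lambda\ge1$,
\begin{equation}\label{scaling}
h(\lambda r)\le\Lambda\lambda^{-\beta}h(r)\qquad\text{for all }\lambda\ge1,\ r>0.
\end{equation}
No constant below depends on $\nu$ except through $\beta$ and $\Lambda$. The main example is
\begin{equation}\label{frac}
\nu(z)=(1-s)|z|^{-n-2s},\qquad s\in[s_0,1),
\end{equation}
for which $V(r)/V(R)=(r/R)^s$ and one may take $\beta=2s_0$. Truncated kernels are also allowed. So are kernels with the critical tail $|z|^{-n-2}$, for which $V(r)\asymp r/\sqrt{\log r}$ at infinity.

We consider the operators
\[
\cL u(x):=\mathrm{P.V.}\int_{\R^n}\Phi\bigl(x,y,u(x)-u(y)\bigr)\,\nu(x-y)\,dy,
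\]
where $\Phi$ is measurable, Lipschitz in its last variable, and satisfies
\begin{equation}\label{coef}
\Phi(x,y,0)=0,\qquad\Phi(y,x,-t)=-\Phi(x,y,t),\qquad\Lambda^{-1}\le\partial_t\Phi\le\Lambda.
\end{equation}
In the \emph{linear case} $\Phi(x,y,t)=K(x,y)t$ we write $L$ or $L_K$ for the operator. The coefficient is random and jointly measurable, and we assume the following.
\begin{itemize}
\item[(P1)] The law of $\Phi$ is invariant under the shifts $(x,y)\mapsto(x+k,y+k)$, $k\in\Z^n$.
\item[(P2)] The restrictions of $\Phi$ to $S\times S\times\R$ and to $S'\times S'\times\R$ are independent whenever $S,S'\subset\R^n$ are at distance at least $1$ in the maximum norm.
\end{itemize}
Examples are $K(x,y)=a(x)a(y)$ with a random checkerboard $a$, kernels with i.i.d.\ values on the unordered pairs of unit cubes, and deterministic periodic coefficients. Weak solutions are defined in Section~\ref{sec:prelim}. They are always assumed to be bounded on $\R^n$.

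\begin{theorem}[Interior regularity]\label{thm:int}
Assume \eqref{scaling}, \eqref{coef}, {\rm(P1)} and {\rm(P2)}. Let $\sigma\in(0,n)$, $M>0$ and $\gamma\in(0,1]$ with $\gamma<\beta$. There are a constant $C=C(n,\beta,\Lambda,\sigma,\gamma)$ and a random variable $\X\ge1$ with
\begin{equation}\label{tail}
\PP[\X>t]\le C\exp(-t^\sigma)\qquad\text{for all }t>0
\end{equation}
such that the following holds. If $R\ge\X$ and $u$ is a weak solution of $\cL u=f$ in $B_R$ with
\[
\|u\|_{L^\infty(\R^n)}+h(R)^{-1}\|f\|_{L^\infty(B_R)}\le MR^\gamma,
\]
then
\[
\osc_{B_r}u\le CMr^\gamma\qquad\text{for all }r\in[\X,R].
\]
In the linear case $\X$ does not depend on $M$.
\end{theorem}

For the kernels \eqref{frac} with $s_0>\frac12$, the choice $\gamma=1$ gives a Lipschitz estimate that is uniform as $s\to1$. For $s\le\frac12$ we obtain every exponent below $2s$.

\subsection{Boundary regularity and Green function estimates}
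Let $\alpha\in(0,1]$ and let $e$ be a unit vector. We call an open set $\Omega$ \emph{flat in $B_R$} if
\begin{equation}\label{flat}
\{x\in B_R:x\cdot e>\phi(|x|)\}\subset\Omega\cap B_R\subset\{x:x\cdot e\ge-\phi(|x|)\},\qquad\phi(t):=\frac t{10}\Bigl(\frac tR\Bigr)^\alpha.
\end{equation}
If $\Omega$ is a $C^{1,\alpha}$ domain with $0\in\partial\Omega$ and inner normal $e$, then $\eps^{-1}\Omega$ is flat in $B_R$ for $R\le c/\eps$. We write $D_r:=B_{r/8}(re/2)$.

\begin{theorem}[Boundary regularity and Hopf lemma]\label{thm:bdry}
Consider the linear case under the same assumptions, and let $\sigma\in(0,n)$. There are $C=C(n,\beta,\Lambda,\sigma,\alpha)$ and a random variable $\X\ge1$ satisfying \eqref{tail} such that the following holds for all $\X\le r\le R$, all $e$, and all $\Omega$ that are flat in $B_R$.
\begin{enumerate}
\item[(i)] If $Lu=f$ in $\Omega\cap B_R$ and $u=0$ in $B_R\setminus\Omega$, then
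\[
\sup_{B_r}|u|\le C\,\frac{V(r)}{V(R)}\Bigl(\|u\|_{L^\infty(\R^n)}+h(R)^{-1}\|f\|_{L^\infty(\Omega\cap B_R)}\Bigr).
\]
\item[(ii)] If $u\ge0$ in $\R^n$ and $Lu\ge0$ in $\Omega\cap B_R$, then
\[
\inf_{D_r}u\ge\frac1C\,\frac{V(r)}{V(R)}\,\inf_{D_R}u.
\]
\end{enumerate}
\end{theorem}

For the kernels \eqref{frac}, part (i) is the boundary $C^s$ estimate, and part (ii) shows that it is sharp in almost every environment. The tail \eqref{tail} is also essentially sharp: by Proposition~\ref{prop:sharp}, part (i) fails for every $\sigma>n$.

Our application concerns the Green function $G_\eps$ of the linear operator with coefficient $K(x/\eps,y/\eps)$ in a domain $\Omega$. For $x\in\Omega$ let $d(x):=\dist(x,\partial\Omega)$ and let $\bar x$ be a nearest boundary point. Let $\X_x$ be the scale of Theorem~\ref{thm:bdry} for the shifted kernel $K(\cdot+\bar x/\eps,\cdot+\bar x/\eps)$, which again satisfies (P1) and (P2).

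\begin{corollary}\label{cor:green}
Let $n\ge3$, let $\nu$ be given by \eqref{frac}, and let $\Omega$ be a bounded connected $C^{1,\alpha}$ domain. If $d(x)\ge\eps\X_x$ and $d(y)\ge\eps\X_y$, then
\[
G_\eps(x,y)\asymp\frac1{|x-y|^{n-2s}}\min\Bigl\{\frac{d(x)}{|x-y|},1\Bigr\}^s\min\Bigl\{\frac{d(y)}{|x-y|},1\Bigr\}^s,
\]
with constants depending only on $n,s_0,\Lambda,\sigma,\alpha$ and $\Omega$.
\end{corollary}

\subsection{Further comparison with previous results}
The closest work is \cite{KNW26}. If $\Phi$ is periodic, then $\X$ is deterministic, and hence bounded by \eqref{tail}. Our theorems therefore contain the large scale estimates of that paper for bounded solutions. Even in the periodic case they add nonlinear equations in the interior, uniformity in $s$, the lower bounds, and the endpoint boundary exponent $s$ for measurable coefficients. In \cite{KNW26} this exponent requires H\"older continuous coefficients. We do not address the other theme of that paper, optimal convergence rates. Our rate, in Theorem~\ref{thm:hom}, is a small power.

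Qualitative homogenization of nonlocal equations in random media is studied in \cite{KPZ19,CCKW21,JHMZ26}. For long-range conductance models, convergence rates are proved in \cite{CCKW25} and, at the critical exponent, in \cite{BD26,CGW26}. H\"older and heat kernel estimates for such models are given in \cite{CKW20}. When $s\to1$ and $\eps\to0$ simultaneously, the limit operator depends on their relative speed \cite{BMS26,FS26}. Under our assumptions a scaling limit need not exist at all, because $\E K(x,x+z)$ may oscillate with $|z|$.

For translation invariant operators, the sharp boundary behavior is known in great generality \cite{KKLL19,RW24,GR26}, and \cite{KW24} treats H\"older coefficients. Kassmann, Kim and Lee \cite{KKL23} proved near-diagonal Green function bounds that are uniform as $s\to1$, and they asked for such bounds up to the boundary. Corollary~\ref{cor:green} provides them on large scales. If $K(x,y)=K(x-y)$ is deterministic, then by scaling it provides them at all points.

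\subsection{Proof strategy}
We replace the homogenized operator by the averaged resolvent $Q_\ell$ at a length scale $\ell$. This is a deterministic map which commutes with translations. There are three steps.

First, the resolvent is close to $Q_\ell$ with overwhelming probability. A Meyers estimate shows that it hardly changes when the coefficient is altered on a small proportion of space, and concentration of measure in the Hamming distance then applies. Combining elliptic estimates with independence in this way goes back to Yurinskii \cite{Yur86} and Naddaf and Spencer \cite{NS98}.

Second, a solution on a scale much larger than $\ell$ is almost a fixed point of $Q_\ell$, and hence of its powers. Since $Q_\ell$ commutes with translations, each application gains a fixed amount of H\"older regularity, as in the difference quotient argument of \cite[Chapter~5]{CC95}. This gives Theorem~\ref{thm:int}.

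Third, we determine the boundary behavior. Solutions in a nested family of half-spaces have orthogonal increments, and by stationarity these increments share the total energy equally. This shows that half-space solutions grow like $V$ in mean square, which is an analogue of the theorem of Sparre Andersen \cite{Spa54} for random walks. We then take such a solution for a second, auxiliary realization of the medium and use it as a barrier, with errors that are summable over the scales.

\section{Preliminaries}\label{sec:prelim}

Constants $C,c$ depend only on $n,\beta,\Lambda$ and on the exponents in the statement at hand. A dyadic number is an integer power of $2$. Suprema are essential suprema, and $\|\cdot\|_p$ is the norm of $L^p(\R^n)$. A \emph{coefficient} is a function satisfying \eqref{coef}. A \emph{kernel} is a symmetric function $K$ with values in $[\Lambda^{-1},\Lambda]$. This section is deterministic.

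The function $h$ is nonincreasing, $\int_{|z|>r}\nu\le h(r)$, and for $\lambda\ge1$
\[
\Lambda^{-1/2}\lambda^{\beta/2}V(r)\le V(\lambda r)\le\lambda V(r).
\]
Our assumptions are invariant under $\nu\mapsto\ell^n\nu(\ell\,\cdot)/h(\ell)$. We may thus normalize any given length to be $1$, with $h(1)=1$. They are also invariant under $\Phi\mapsto\Phi(\cdot,\cdot,A\,\cdot)/A$ for $A>0$.

\subsection{Weak solutions}
We write $\Delta_zu:=u(\cdot+z)-u$ and
\[
\Gamma(u):=\int_{\R^n}|\Delta_zu|^2\nu(z)\,dz,\qquad\Gamma_r(u):=\int_{B_r}|\Delta_zu|^2\nu(z)\,dz.
\]
Let $\cH:=\{v\in L^2:\Gamma(v)\in L^1\}$, and let $\cH_0(D)$ consist of the $v\in\cH$ that vanish a.e.\ outside $D$. Set
\[
\cE(u,\varphi):=\frac12\iint\Phi\bigl(x,y,u(x)-u(y)\bigr)\bigl(\varphi(x)-\varphi(y)\bigr)\nu(x-y)\,dx\,dy,
\]
and $\cE(u):=\cE(u,u)$. Let $u$ be bounded, with $\Gamma(u)$ locally integrable in an open set $B$, and let $D\subset B$. We say that $\cL u\le f$ in $D$ if $\cE(u,\varphi)\le\int f\varphi$ for all nonnegative $\varphi\in\cH_0(D)$ with compact support in $B$. Supersolutions and solutions are defined accordingly.

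We use four elementary facts.
\begin{itemize}
\item \emph{Linearization.} For given $u$ and $v$ we have $\cL u-\cL v=L_K(u-v)$, where the kernel $K$ is a difference quotient of $\Phi$.
\item \emph{Truncation.} If $u=v$ in $B_{2r}$, then in $B_r$
\begin{equation}\label{trunc}
|\cL u-\cL v|\le C\sum_{k\ge1}h(2^kr)\sup_{B_{2^{k+1}r}}|u-v|.
\end{equation}
\item \emph{Positive parts.} Let $\lambda,F\ge0$ be constants. If $(\lambda+L)u\le F$ in $D$ and $u\le0$ in $B\setminus D$, then $(\lambda+L)u^+\le F$ in $B$. To see this, test with $\varphi\min\{ku^+,1\}$ and let $k\to\infty$.
\item \emph{Caccioppoli identity.} In the linear case, for a Lipschitz cutoff $\eta$,
\begin{equation}\label{cacc}
\cE(\eta w)=\cE(w,\eta^2w)+\frac12\iint w(x)w(y)\bigl(\eta(x)-\eta(y)\bigr)^2K(x,y)\nu(x-y)\,dx\,dy.
\end{equation}
If $0\le\eta\le1$ and $|\nabla\eta|\le1/r$, then $\Gamma(\eta)\le h(r)$.
\end{itemize}

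\subsection{Regularity for measurable kernels}
The next two lemmas are of a well-known type; see \cite{Pon04} and \cite{Sil06,Kas09}. Since we need them uniformly in $\nu$, we prove them in Appendix~\ref{sec:app}.

\begin{lemma}\label{lem:poin}
For $p\in\{1,2\}$ we have $\fint_{B_r}|u-(u)_{B_r}|^p\le Ch(r)^{-p/2}\fint_{B_{3r}}\Gamma_r(u)^{p/2}$.
\end{lemma}

The mean $(u)_{B_r}$ may be omitted if $u$ vanishes on a fixed proportion of $B_r$. We denote by $A_\eta$ the operator that averages over the cubes of the grid $\eta\Z^n$. By covering, $\int_S|u-A_\eta u|^2\le Ch(\eta)^{-1}\int_{S'}\Gamma(u)$, where $S'$ is the $C\eta$-neighborhood of $S$.

\begin{lemma}\label{lem:dg}
Let $L=L_K$ for a kernel $K$.
\begin{enumerate}
\item[(a)] For each $\epsilon>0$ there is $\mu>0$ with the following property. If $w\le1$ in $\R^n$, $Lw\le h(r)$ in $B_{2r}$ and $|\{w>0\}\cap B_{2r}|\le\mu|B_{2r}|$, then $w\le\epsilon$ in $B_r$.
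\item[(b)] For each $\mu>0$ there is $\kappa>0$ with the following property. If $u\ge0$ in $\R^n$, $Lu\ge-\kappa h(r)$ in $B_{10r}$ and $|\{u\ge1\}\cap B_{2r}|\ge\mu|B_{2r}|$, then $u\ge\kappa/2$ in $B_r$.
\item[(c)] There is $\alpha_0\in(0,\beta/2)$ with the following properties. If $0\le w\le1$, $Lw\le h(r)$ in $B_r$ and $w$ vanishes on a half-ball of $B_r$, then $w(x)\le C(|x|/r)^{\alpha_0}$. If $|u|\le1$ and $|Lu|\le h(r)$ in $B_r$, then $|u(x)-u(y)|\le C(|x-y|/r)^{\alpha_0}$ in $B_{r/2}$. The latter also holds if $|Lu|\le h(r)$ in a half-ball and $u$ vanishes on the other half.
\item[(d)] Let $D\subset B_r$ and $F\ge0$, and let $\Gamma(u)$ be integrable near $\overline D$. If $Lu\le Fh(r)$ in $D$ and $u\le0$ outside $D$, then $u\le CF$.
\end{enumerate}
\end{lemma}

By (b), a lower bound for a nonnegative supersolution on one ball propagates to an adjacent ball with the loss of a constant factor. We refer to repeated use of this as \emph{chaining}.

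\subsection{Resolvents}
The following lemma says that a massive equation is local up to long jumps.

\begin{lemma}\label{lem:exit}
Let $F\ge0$ and $(h(\ell)+L)w\le F$ in $B_d$. Then
\[
h(\ell)\,w\le F+Ch(d)\|w\|_\infty\qquad\text{in }B_{d/2}.
\]
\end{lemma}

\begin{proof}
Put $\lambda=h(\ell)$. Passing to a multiple of $(w-F/\lambda)^+$, we may assume that $0\le w\le1$ and $F=0$. Let $M$ be the supremum over $B_d$ of $w(x)/h(d-|x|)$, which is finite. Fix $y\in B_d$ and let $8\rho=d-|y|$. On $B_{4\rho}(y)$ we have $w\le m:=4Mh(8\rho)$.

By truncation, the function $v=(w1_{B_{4\rho}(y)}-Ch(\rho)/\lambda)^+$ satisfies $(\lambda+L)v\le0$ in $B_{3\rho}(y)$, and $0\le v\le m$. Hence \eqref{cacc} gives $\lambda\fint_{B_{2\rho}(y)}v^2\le Ch(\rho)m^2$. If $\rho\ge A\ell$ for a large constant $A$, then Lemma~\ref{lem:dg}(a) applies to $v/m-1/32$ and yields $v\le m/16$ in $B_\rho(y)$. If $\rho<A\ell$, then simply $w\le1\le Ch(\rho)/\lambda$.

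In both cases $w(x)\le(M/2+C/\lambda)h(d-|x|)$ on $B_\rho(y)$. Therefore $M\le C/\lambda$.
\end{proof}

For $f\in L^\infty(\R^n)$, let $J_\ell f$ be the bounded solution of
\[
h(\ell)u+\cL u=h(\ell)f\qquad\text{in }\R^n.
\]
If also $f\in L^2$, it exists in $\cH$ by strong monotonicity, and $\|u\|_\infty\le\|f\|_\infty$. For general $f$ it is the limit of the solutions for $f1_{B_k}$, which converge locally by Lemma~\ref{lem:exit} and \eqref{cacc}. Uniqueness also follows from Lemma~\ref{lem:exit}. We write $J_\ell^K$ in the linear case. By linearization, for all $f,f'$ there is a kernel $K$ with
\begin{equation}\label{lin}
J_\ell f-J_\ell f'=J_\ell^K(f-f').
\end{equation}
In particular, $J_\ell f=J_\ell^Kf$ for some kernel $K$.

\begin{lemma}\label{lem:res}
Let $h(1)=1$, $J=J_1^K$ and $\gamma\in[0,\beta)$, and put $\|f\|_*:=\sup_x(1+|x|)^{-\gamma}|f(x)|$. For bounded $f$, $|y|\le1$ and $\eta\le1$,
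\begin{gather}
|Jf(x)|\le\sup_{B_d(x)}|f|+Cd^{-\beta}\|f\|_\infty,\label{local}\\
\|Jf\|_*\le C\|f\|_*,\qquad\|\Delta_yJf\|_*\le C|y|^{\alpha_0}\|f\|_*,\label{weight}\\
\|Jf-f\|_\infty\le C[f]_{C^{\alpha_0}(\R^n)},\label{approx}\\
\|Jf\|_2\le\|f\|_2,\qquad\|J(f-A_\eta f)\|_2\le C\eta^{\beta/2}\|f\|_2.\label{L2}
\end{gather}
\end{lemma}

\begin{proof}
The first bound is Lemma~\ref{lem:exit}. Decomposing $f$ into dyadic annuli around $x$ and using \eqref{local} gives the first bound in \eqref{weight}. The same argument for $f-f(x)$ gives \eqref{approx}. The second bound in \eqref{weight} follows from the first, \eqref{trunc} and Lemma~\ref{lem:dg}(c).

Finally, $\|Jf\|_2^2+\cE(Jf)\le\|f\|_2^2$. By Lemma~\ref{lem:poin}, the operator $(1-A_\eta)J$ has norm at most $C\eta^{\beta/2}$ on $L^2$, and so does its adjoint.
\end{proof}

We combine \eqref{L2} with the interpolation inequality
\begin{equation}\label{interp}
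\|v\|_\infty\le C\|v\|_2^\vartheta\quad\text{if }\|v\|_{C^{\alpha_0}(\R^n)}\le C,\qquad\vartheta:=\frac{\alpha_0}{\alpha_0+n/2}.
\end{equation}
The last lemma is a Meyers estimate of the type found by Bass and Ren \cite{BR13}; see also \cite{KMS15}. It is proved in Appendix~\ref{sec:app}.

\begin{lemma}\label{lem:meyers}
There is $p>1$ such that, if $h(1)=1$ and $\|f\|_\infty\le1$, then $\int_{B_1(x)}\Gamma(J_1f)^p\le C$ for all $x\in\R^n$.
\end{lemma}

\section{Quantitative homogenization of resolvents}\label{sec:hom}

Let $\zeta$ be uniformly distributed in $[0,1)^n$ and independent of $\Phi$. The law of $\widetilde\Phi:=\Phi(\cdot+\zeta,\cdot+\zeta,\cdot)$ is invariant under all translations. With $\widetilde J_\ell$ denoting its resolvent, we define
\[
Q_\ell f:=\E[\widetilde J_\ell f].
\]
The map $Q_\ell$ commutes with translations, and $Q_\ell0=0$. By \eqref{lin}, the difference $Q_\ell f-Q_\ell f'$ obeys the bounds \eqref{local} and \eqref{weight} in terms of $f-f'$.

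Given $\delta>0$, we call a coefficient \emph{regular above $r$} if its resolvents satisfy
\begin{equation}\label{regular}
\|J_\ell f-Q_\ell f\|_{L^\infty(B_{\ell^2})}\le\ell^{-\delta}\max\{1,\|f\|_\infty\}
\end{equation}
for all dyadic $\ell\ge r^{1-\delta}$ and all $f$ with $\|f\|_\infty\le\ell^3$. In the linear case the right-hand side can be replaced by $\ell^{-\delta}\|f\|_\infty$, for all bounded $f$. The main result of this section is the following.

\begin{theorem}\label{thm:hom}
For every $\sigma\in(0,n)$ there is $\delta\in(0,\frac12)$ such that, for each $r\ge1$, both $\Phi$ and $\widetilde\Phi$ are regular above $r$ with probability at least $1-C\exp(-(2r)^\sigma)$.
\end{theorem}

In Theorems~\ref{thm:int} and \ref{thm:bdry}, the scale $\X$ will be the least dyadic number $r\ge r_*$ above which the coefficient is regular, for a large constant $r_*$. It satisfies \eqref{tail}.

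We first compare the resolvents $J_1$ and $J_1'$ of two deterministic coefficients $\Phi$ and $\Phi'$. Let $h(1)=1$, let $N\ge2$ and $\eta$ be dyadic, and let $\eta\le\rho\le\frac12$. Put $\square:=[-N,N)^n$ and
\[
\Psi_z(x,t):=(\Phi'-\Phi)(x+z,x,t)\,1_\square(x)1_\square(x+z),\qquad Y_z:=\sup_{|t|\le2}\frac{|A_\eta\Psi_z(\cdot,t)|}{|t|+\rho^2}.
\]
The measure $\nu(z)h(|z|)^{-1}dz$ on $\{\rho<|z|<2\sqrt nN\}$ has mass at most $C\log(N/\rho)$. Let $\pi$ be its normalization, and put $Z:=\int\fint_\square Y_z\,dx\,\pi(dz)$. If the measure vanishes, put $Z:=0$.

\begin{lemma}\label{lem:stab}
There is $\epsilon_1>0$ such that, for $\|f\|_\infty\le1$, the quantity $\Xi:=|J_1f(0)-J_1'f(0)|$ satisfies the following.
\begin{enumerate}
\item[(a)] If $E\subset\square$ and $\Phi=\Phi'$ for $x,y\in\square\setminus E$, then $\Xi\le CN^{-\beta}+CN^n|E|^{\epsilon_1}$.
\item[(b)] If $\Phi=\Phi'$ for $|x-y|\le\rho$, then
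\[
\Xi\le CN^{-\beta}+CN^n\log(N/\rho)\bigl(\rho+(\eta/\rho)^\beta+Z\bigr)^{\epsilon_1}.
\]
\end{enumerate}
\end{lemma}

\begin{proof}
By \eqref{trunc} and Lemma~\ref{lem:exit}, changing $\Phi'$ to $\Phi$ outside $\square\times\square$ alters $J_1'f(0)$ by at most $CN^{-\beta}$. We make this change. By \eqref{local} we may also assume $f\in L^2$. Let $u=J_1f$ and $v=u-J_1'f$. Testing the difference of the equations with $v$ gives
\[
\|v\|_2^2\le I:=\int_{\R^n}\nu(z)\Bigl|\int_\square\Psi_z(x,\Delta_zu)\,\Delta_zv\,dx\Bigr|\,dz.
\]
By \eqref{interp} it suffices to estimate $I$. Note that $\Psi_z(x,\cdot)$ is $\Lambda$-Lipschitz and vanishes at $0$. Moreover, $\int_{B_{CN}}(\Gamma(u)^p+\Gamma(v))\le CN^n$ by Lemma~\ref{lem:meyers}.

In case (a), the integrand vanishes unless $x\in E$ or $x+z\in E$. Hence
\[
I\le CN^{n/2}\Bigl(\int_E\Gamma(u)\Bigr)^{1/2}\le CN^n|E|^{1/(2p')}.
\]

In case (b), only $\rho<|z|<2\sqrt nN$ contribute. Applying Lemma~\ref{lem:poin} to $u$ and to $u(\cdot+z)$, we find
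\[
\int_{\rho<|z|<2\sqrt nN}\nu(z)\int_\square|\Delta_zu-A_\eta\Delta_zu|^2\,dx\,dz\le C\frac{h(\rho)}{h(\eta)}N^n\le C(\eta/\rho)^\beta N^n,
\]
and likewise for $v$. Thus we may replace $\Delta_zu$ and $\Delta_zv$ in $I$ by their cube averages, at the cost of $CN^n(\eta/\rho)^{\beta/2}$. We can then average $\Psi_z$ over each cube. By the Cauchy--Schwarz inequality and $h(\rho)\le\rho^{-2}$, the remaining term is at most
\begin{equation}\label{remain}
C\rho N^n+CN^{n/2}\Bigl(\int_{|z|>\rho}\nu(z)\int_\square Y_z^2|\Delta_zu|^2\,dx\,dz\Bigr)^{1/2}.
\end{equation}

Let $g$ be the maximal function of $\Gamma(u)^{1/2}1_{B_{CN}}$, so that $\int g^{2p}\le CN^n$. Summing Lemma~\ref{lem:poin} with exponent $1$ over dyadic balls gives
\[
|\Delta_zu(x)|\le Ch(|z|)^{-1/2}\bigl(g(x)+g(x+z)\bigr).
\]
Since $Y_z\le C$, H\"older's inequality bounds the inner integral in \eqref{remain} by $CN^nh(|z|)^{-1}(\fint_\square Y_z)^{1/p'}$. By Jensen's inequality, the double integral is at most $CN^n\log(N/\rho)Z^{1/p'}$. This proves (b).
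\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:hom}]
Fix $\sigma'\in(\sigma,n)$ and a large dyadic $\ell$. We rescale so that $\ell=1=h(1)$. The range of dependence becomes $\eps=1/\ell$. In Steps 1 and 2 we fix $f$ with $\|f\|_\infty\le1$, and we show that for some $\delta_0>0$ and every $x$,
\begin{equation}\label{point}
\PP\bigl[\,|J_1f(x)-\E J_1f(x)|>\eps^{\delta_0}\bigr]\le C\exp(-\eps^{-\sigma'}).
\end{equation}
This does not use (P1), so we may take $x=0$. For small $\kappa>0$ and $\kappa'\ll\kappa$, choose dyadic numbers
\[
\eta\asymp\eps^{1-\kappa},\qquad\rho\asymp\eps^{1-2\kappa},\qquad b\asymp\eps^{1-3\kappa},\qquad N\asymp\eps^{-\kappa'}.
\]

\textbf{Step 1. Long jumps.} Let $\Phi'$ equal $\Phi$ for $|x-y|\le\rho$ and $\E\Phi$ otherwise. Then $\Psi_z$ is centered. Fix $z$ and consider a grid of cubes of side at least $\eps$. The restriction of $\Psi_z$ to a cube $S$ depends only on $\Phi$ over $S\cup(S+z)$. By (P2), the grid therefore splits into $C(n)$ families, within each of which these restrictions are independent. Hoeffding's lemma and H\"older's inequality show that an average $\xi$ of $m$ bounded variables, each determined by $\Psi_z$ on a different cube, satisfies
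\begin{equation}\label{hoeff}
\E\exp\bigl(\theta(\xi-\E\xi)\bigr)\le\exp(C\theta^2/m)\qquad(\theta\in\R).
\end{equation}

We apply this first to the quotient in the definition of $Y_z$, for fixed $t$, with cubes of side $\eps$ and $m\asymp\eps^{-\kappa n}$. The quotient is $C\rho^{-2}$-Lipschitz in $t$. A union bound over an $\eps^3$-net of values of $t$ thus gives $\E Y_z\le C\eps^{\kappa/3}$. Next we apply \eqref{hoeff} to $\xi=\fint_\square Y_z$, with cubes of side $\eta$ and $m\ge\eta^{-n}$. By Jensen's inequality the same bound holds for $Z$. Hence
\[
\PP[Z>C\eps^{\kappa/3}]\le\exp\bigl(-c\,\eps^{-n+(n+1)\kappa}\bigr).
\]
Outside this event, Lemma~\ref{lem:stab}(b) shows that $|J_1f(0)-J_1'f(0)|$ is bounded by a positive power of $\eps$, provided $\kappa'$ is small in terms of $\kappa$.

\textbf{Step 2. Short jumps.} Tile $\square$ by $m\ge b^{-n}$ blocks of side $b$. Remove from each block the $\eps$-neighborhood of its faces, and call the rest its core. Let $\Phi^\flat$ equal $\Phi'$ if $x$ and $y$ lie in the same core, and $\E\Phi$ otherwise. Let $E$ be the set of points of $\square$ within distance $2\rho$ of a face. Then $\Phi^\flat=\Phi'$ for $x,y\in\square\setminus E$, and $|E|\le CN^n\eps^\kappa$. By Lemma~\ref{lem:stab}(a), the variable $F:=J_1^\flat f(0)$ differs from $J_1'f(0)$ by a positive power of $\eps$.

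Now $F$ is a function of $m$ independent variables, namely the restrictions of $\Phi$ to the cores. By Lemma~\ref{lem:stab}(a) again, changing $\eps^\kappa m$ of them alters $F$ by at most a positive power of $\eps$. In a product of $m$ probability spaces, the Hamming neighborhood of radius $tm$ of a set of measure at least $\frac12$ has measure at least $1-2e^{-ct^2m}$; see \cite[Chapter~1]{Led01}. We apply this with $t=\eps^\kappa$ to the sets where $F$ lies below and above its median. It follows that $F$ is within a positive power of $\eps$ of its median, outside an event of probability $4\exp(-c\,\eps^{-n+(3n+2)\kappa})$.

Choose $\kappa$ with $(3n+2)\kappa<n-\sigma'$. Since $|J_1f|\le1$, we obtain \eqref{point}.

\textbf{Step 3. Uniformity in $f$.} We now choose new dyadic parameters $N\asymp\eps^{-\delta_1}$ and $\eta=N^{-A}$, where $A$ is a large integer and $\delta_1$ is small in terms of $A$, $\delta_0$ and $\sigma'$. Fix $x$. Given $\|f\|_\infty\le1$, restrict $f$ to a union of unit cubes that contains $B_N(x)$ and lies in $B_{CN}(x)$. Then apply $A_\eta$, and round the values towards zero to $N^{-1}\Z$. Call the result $\hat f$. By \eqref{lin}, \eqref{local}, \eqref{L2} and \eqref{interp}, every coefficient satisfies
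\[
|J_1f(x)-J_1\hat f(x)|\le CN^{-\beta}+C(\eta^{\beta/2}N^{n/2})^\vartheta+N^{-1}\le CN^{-\beta/2}.
\]
There are at most $\exp(N^C)$ possible functions $\hat f$.

In the present units $|\zeta|\le\sqrt n\,\eps$, and $\widetilde J_1\hat f(x)=J_1[\hat f(\cdot-\zeta)](x+\zeta)$. Since $\|\hat f(\cdot-\zeta)-\hat f\|_2^2\le CN^C\eps$, the bounds \eqref{weight}, \eqref{L2} and \eqref{interp} give
\[
|\widetilde J_1\hat f(x)-J_1\hat f(x)|\le C\eps^{\alpha_0}+C(N^C\eps)^{\vartheta/2}.
\]
The same bound follows for $|Q_1\hat f(x)-\E J_1\hat f(x)|$.

We take a union bound in \eqref{point} over all $\hat f$ and over an $\eps$-net of points $x\in B_{1/\eps}$, and we use the H\"older estimate between the points of the net. For some $\delta>0$, both $J_1f$ and $\widetilde J_1f$ are then within $\eps^\delta/2$ of $Q_1f$ on $B_{1/\eps}$ for all $\|f\|_\infty\le1$, outside an event of probability $C\exp(-\eps^{-\sigma'}/2)$.

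We return to the original units. We apply this to $\Phi(\cdot,\cdot,M\,\cdot)/M$ for each dyadic $M\in[1,2\ell^3]$, and we sum over dyadic $\ell\ge r^{1-\delta}$. Decreasing $\delta$ so that $(1-\delta)\sigma'>\sigma$ completes the proof.
\end{proof}

\section{Large scale interior regularity}

In this section we prove Theorem~\ref{thm:int}. We fix $\gamma\in(0,1]$ with $\gamma<\beta$, and we begin with the smoothing property of the averaged resolvent.

\begin{lemma}\label{lem:smooth}
There is an integer $k=k(n,\beta,\Lambda)$ with the following property. If $f$ is bounded and $|f(x)|\le S(\rho+|x|)^\gamma$, then $v=Q_\rho^kf$ satisfies, for $t\le\rho$,
\[
\osc_{B_t}v\le CS\rho^\gamma\frac t\rho,\qquad\inf_{a\in\R,\,b\in\R^n}\sup_{B_t}|v-a-b\cdot x|\le CS\rho^\gamma\Bigl(\frac t\rho\Bigr)^{1+\alpha_0}.
\]
\end{lemma}

\begin{proof}
We normalize $\rho=S=1$ and put $v_j=Q_1^jf$. By \eqref{weight}, $\|v_j\|_*\le C_j$. Translation invariance gives $\Delta_yv_{j+1}=Q_1[v_j(\cdot+y)]-Q_1v_j$. Hence \eqref{weight} yields
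\[
\|\Delta_y^2v_{j+1}\|_*\le C|y|^{\alpha_0}\|\Delta_yv_j\|_*\qquad\text{for }|y|\le1.
\]
Suppose that $\|\Delta_yv_j\|_*\le C|y|^a$ for some $a\in[0,1]$. Iterating the identity $\Delta_y=\frac12\Delta_{2y}-\frac12\Delta_y^2$, we obtain $\|\Delta_yv_{j+1}\|_*\le C|y|^{\min\{a+\alpha_0/2,1\}}$. After finitely many steps we reach $\|\Delta_yv_k\|_*\le C|y|$ and $\|\Delta_y^2v_k\|_*\le C|y|^{1+\alpha_0}$. Thus $v_k$ is bounded in $C^{1,\alpha_0}(B_1)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:int}]
Replacing $\Phi$ by $\Phi(\cdot,\cdot,M\,\cdot)/M$, we may assume $M=1$. In the linear case this does not change $\Phi$. Let $r\ge r_*$ be dyadic, let $\Phi$ be regular above $r$, and put
\[
S=S(r):=1+\sup_{t\ge r}t^{-\gamma}\osc_{B_t}u.
\]
We show that $S\le r$ implies $S\le C_0$, with $C_0\ge3$ independent of $r_*$. This suffices. Indeed, $S(r)\le3$ for $r\ge R$ and $S(r)\le2S(2r)$, so a descending induction applies once $r_*\ge2C_0$.

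\textbf{Step 1. The solution is almost a fixed point.} Let $\rho\ge r$ be dyadic and $8\le N\le\min\{\rho,R/\rho\}$. Put $\hat u=(u-u(0))1_{B_{N\rho}}$. Then $\|\hat u\|_\infty\le S(N\rho)^\gamma\le\rho^3$. By \eqref{trunc}, \eqref{scaling} and $\gamma<\beta$,
\[
|\cL\hat u|\le CS(N\rho)^\gamma h(N\rho)\qquad\text{in }B_{N\rho/2}.
\]
By linearization, $w=\hat u-J_\rho\hat u$ solves $(h(\rho)+L_K)w=\cL\hat u$ there, for some kernel $K$. Lemma~\ref{lem:exit} and \eqref{regular} therefore give
\[
|\hat u-Q_\rho\hat u|\le CS(N\rho)^\gamma(N^{-\beta}+\rho^{-\delta})\qquad\text{in }B_{N\rho/4}.
\]
We write $\hat u-Q_\rho^k\hat u=\sum_{j<k}(Q_\rho^j\hat u-Q_\rho^jQ_\rho\hat u)$ and apply \eqref{local} repeatedly on balls of radius $N\rho/(8k)$. This yields
\begin{equation}\label{fixed}
|\hat u-Q_\rho^k\hat u|\le CS(N\rho)^\gamma(N^{-\beta}+\rho^{-\delta})\qquad\text{in }B_\rho.
\end{equation}

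\textbf{Step 2. Summation over scales.} Let $\theta$ be small and let $t\in[r,\theta R]$ be dyadic. Put $A=2/(\beta-\gamma)$, and let $m=m(t)$ be the largest dyadic number with $m^{A+2}\le\min\{t^\delta,R/t\}$. It is large if $r_*$ is large and $\theta$ is small. For $\rho=mt$ and $N=m^A$, the right-hand side of \eqref{fixed} is at most $CSt^\gamma/m$.

If $\gamma<1$, Lemma~\ref{lem:smooth} gives $\osc_{B_t}u\le CSt^\gamma m^{\gamma-1}$. The scales $t\ge\theta R/2$ contribute at most $C/\theta$ to $S$. Hence $S\le C/\theta+S/2$.

If $\gamma=1$, Lemma~\ref{lem:smooth} provides $a_t\in\R$ and $b_t\in\R^n$ with
\[
\sup_{B_t}|u-a_t-b_t\cdot x|\le CSt\,m(t)^{-\alpha_0}.
\]
Consequently $|b_t-b_{t/2}|\le CS\,m(t)^{-\alpha_0}$ for $t\ge2r$. The sum $\epsilon$ of $m(t)^{-\alpha_0}$ over all dyadic $t\in[r,\theta R]$ is at most $C(r_*^{-c}+\theta^c)$. At the largest such $t$ we have $|b_t|\le C/\theta+C\epsilon S$. Summing the increments, we obtain $t^{-1}\osc_{B_t}u\le C/\theta+C\epsilon S$ for all these $t$. Again $S\le C/\theta+S/2$, once $\theta$ is small and $r_*$ is large.
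\end{proof}

\section{Large scale boundary regularity of optimal order}

In this section we prove Theorem~\ref{thm:bdry}. All operators are linear. We use orthonormal coordinates with $x_n=x\cdot e$, and we put $H_a:=\{x_n>a\}$ and $H:=H_0$. Given $R>0$, we write
\[
q:=h(R),\qquad\psi(t):=\frac{V(t)}{V(R)},\qquad\text{so that}\quad q=h(t)\psi(t)^2.
\]
Let $K'$ be a kernel, with operator $L'$ and resolvents $J'_\ell$. Let $U$ be the increasing limit, as $k\to\infty$, of the solutions $u\in\cH_0(H)$ of $(q+L')u=q1_{B_k}$ in $H$. Then
\[
0\le U\le1,\qquad U=0\ \text{ outside }H,\qquad L'U=q(1-U)\ \text{ in }H.
\]
In probabilistic terms, $U$ is the probability of remaining in $H$ until an exponential time of rate $q$. We measure its size at scale $t$ by
\[
P(t):=1+\frac1{\psi(t)}\sum_{k\ge0}\Bigl(\frac{V(t)}{V(2^kt)}\Bigr)^{3/2}\sup_{B_{2^kt}}U.
\]

\subsection{Half-space solutions in mean square}
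The following proposition uses stationarity only. We will apply it to the shifted kernel $\widetilde K$ from Section~\ref{sec:hom}.

\begin{proposition}\label{prop:ann}
Let $K'$ be a random kernel whose law is invariant under all translations. Then, for $0<r\le R$,
\[
c\,\psi(r)^2\le\E\Bigl[\sup_{B_r}U^2\Bigr]\le C\psi(r)^2\qquad\text{and}\qquad\E[P(r)^2]\le C.
\]
\end{proposition}

\begin{proof}
Let $M$ be a large multiple of $r$, and let $\square=[-M,M]^n$. Let $\cE_q(v):=\cE(v)+q\|v\|_2^2$, where $\cE$ is the form of $K'$. Let $u_a\in\cH_0(H_a)$ solve $(q+L')u_a=q1_\square$ in $H_a$. Then $u_a$ is the $\cE_q$-orthogonal projection of $J_R'1_\square$ onto $\cH_0(H_a)$. These spaces are nested, so the increments $w_a:=u_a-u_{a+r}$, $a\in r\Z$, are orthogonal. Since $u_M=0$, we obtain for large $M$
\begin{equation}\label{parseval}
\frac12q|\square|\le\sum_{a\in r\Z\cap[-2M,M)}\cE_q(w_a)=q\int_\square u_{-2M}\le q|\square|.
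\end{equation}
For the first inequality we used $q\int_\square u_{-2M}\ge2q\int_\square\varphi-\cE_q(\varphi)$. Here $\varphi$ is a cutoff which equals $1$ on $\square$ and is supported in $(1+c)\square$, so that $\cE(\varphi)\le Ch(M)M^n$.

\textbf{Step 1. The upper bound.} The function $w_a$ vanishes outside $H_a$, and it equals $u_a$ on $\{a<x_n<a+r\}$. By Lemma~\ref{lem:poin} and \eqref{parseval},
\[
h(r)\sum_a\int_{\{a<x_n<a+r\}}u_a^2\le Cq|\square|.
\]
For $x\in\frac12\square$, the function $u_a$ dominates the solution with right-hand side $q1_{B_{M/2}(x)}$. We restrict the integrals to $\frac12\square$, take expectations and let $M\to\infty$. Stationarity and monotone convergence give $\fint_0^r\E[U(te)^2]\,dt\le C\psi(r)^2$. This holds for every $r>0$. Since the law of $U(x)$ depends only on $x_n$, it follows that $\E\fint_{B_r}U^2\le C\psi(r)^2$.

We have $L'U\le q$ in $\R^n$. By truncation, Chebyshev's inequality and Lemma~\ref{lem:dg}(a), for any $\epsilon>0$,
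\[
\sup_{B_t}U\le C_\epsilon\Bigl(\fint_{B_{2t}}U^2\Bigr)^{1/2}+\epsilon\Bigl(\psi(t)^2+\sum_{k\ge1}\frac{h(2^kt)}{h(t)}\sup_{B_{2^kt}}U\Bigr).
\]
Let $\Upsilon$ be the supremum over $t\ge r$ of $\E[\sup_{B_t}U^2]^{1/2}/\psi(t)$. It is finite because $U\le1$, and the scales $t\ge R$ contribute at most $1$. Since $\sum_kV(t)/V(2^kt)\le C$, we get $\Upsilon\le C_\epsilon+C\epsilon(1+\Upsilon)$. Hence $\Upsilon\le C$. The bound on $P(r)$ follows by Minkowski's inequality.

\textbf{Step 2. The lower bound.} The increment $w_a$ minimizes $\cE_q$ in $u_a+\cH_0(H_{a+r})$. We compare it with $\eta u_a$, where the cutoff $\eta=\eta(x_n)$ equals $1$ for $x_n\le a+r$ and $0$ for $x_n\ge a+2r$. By \eqref{cacc},
\[
\cE_q(w_a)\le C\int_{\{a<x_n<a+2r\}}u_a(x)\Bigl(q+\int u_a(x+z)\min\{1,|z|^2/r^2\}\nu(z)\,dz\Bigr)dx.
\]
We sum over $a$. By the symmetry of $J_R'$ and \eqref{local}, the points $x\notin2\square$ contribute at most $Ch(r)\int_{\R^n\setminus2\square}J_R'1_\square=o(M^n)$. For $x\in2\square$ we bound $u_a$ by the analogue of $U$ in $H_a$, and we use stationarity. Letting $M\to\infty$ in \eqref{parseval}, we obtain
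\[
q\le C\,\E\Bigl[\sup_{B_{2r}}U\cdot h(r)\psi(r)P(r)\Bigr].
\]
The Cauchy--Schwarz inequality and Step 1 give $\E[\sup_{B_{2r}}U^2]\ge c\,\psi(r)^2$. It remains to replace $r$ by $r/2$.
\end{proof}

\subsection{Comparison of two media}
From now on we denote the radius in Theorem~\ref{thm:bdry} by $R_0$. Thus $\Omega$ is flat in $B_{R_0}$, and $\phi(t)=\frac t{10}(t/R_0)^\alpha$. Let $1\le r\le R\le R_0$, and let $K$ and $K'$ be two kernels which are both regular above $r$.

By \eqref{flat} there is a Lipschitz function $0\le\chi\le1$ which vanishes outside $\Omega\cap B_{R_0}$ and satisfies
\[
\chi=1\quad\text{on }\{x\in B_{R_0/2}:x_n\ge2\phi(\max\{|x|,r\})\}.
\]
Put $g:=\chi U$. Let $v_t\in g+\cH_0(\Omega\cap B_t)$ be the solution of $Lv_t=0$ in $\Omega\cap B_t$. Then $0\le v_t\le1$, and $v_t$ vanishes outside $\Omega$. The next lemma shows that $g$, which was built from $K'$, is almost a solution for $K$ at each scale.

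\begin{lemma}\label{lem:comp}
There is $\delta'>0$ such that, with $\omega(t):=t^{-\delta'}+(t/R_0)^{\delta'}$,
\[
-C\bigl(\omega(t)P(t)+\psi(t)\bigr)\psi(t)\le v_t-g\le C\omega(t)P(t)\psi(t)\qquad\text{in }\R^n,
\]
whenever $r\le t\le R$ and $\min\{t,R_0/t\}\ge C$.
\end{lemma}

\begin{proof}
Let $\Theta=P(t)\psi(t)$, $A=6/\alpha_0$, $N=\min\{t,R_0/t\}^{\delta_1}$ and $\eta=N^{-A}$. Let $\ell$ be the dyadic number in $[tN^{-A^2},2tN^{-A^2})$. If $\delta_1$ is small and $N$ is large, then
\begin{equation}\label{param}
\ell\ge t^{1-\delta},\qquad(t/\ell)^2\ell^{-\delta}\le N^{-3},\qquad4Nt\le R_0,\qquad2\phi(2Nt)\le\eta t.
\end{equation}
With $\delta'=\beta\delta_1/4$ we have $N^{-1}\le N^{-\beta/4}\le\omega:=\omega(t)$.

\textbf{Step 1. Truncation.} Let $\xi$ be a standard cutoff between $B_{Nt}$ and $B_{2Nt}$, and put $\hat U=\xi U$ and $\hat v=\xi v_t$. By the definition of $P$, we have $q\le h(t)\Theta$ and
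\[
\sup_{B_{\lambda t}}U\le C\bigl(V(\lambda t)/V(t)\bigr)^{3/2}\Theta\qquad\text{for }\lambda\ge1.
\]
Hence \eqref{trunc} and Lemma~\ref{lem:dg}(c) give
\begin{equation}\label{Uhol}
0\le\hat U\le CN^2\Theta,\qquad|\hat U(x)-\hat U(y)|\le CN^2\Theta\,(|x-y|/t)^{\alpha_0}.
\end{equation}
Since $\sum_{2^k\ge N}(V(t)/V(2^kt))^{1/2}\le CN^{-\beta/4}$, we also have
\begin{align*}
0\le L'\hat U&\le q+C\omega h(t)\Theta&&\text{in }H\cap B_{2t},\\
0\le L\hat v&\le C\omega h(t)\Theta&&\text{in }\Omega\cap B_t.
\end{align*}
In particular, $0\le\hat v\le CN^2\Theta$ by Lemma~\ref{lem:dg}(d).

\textbf{Step 2. An approximate solution for $L$.} Let $w=J_\ell\hat U$ and $w'=J_\ell'\hat U$. By \eqref{approx} and \eqref{Uhol}, both are within $CN^2\Theta(\ell/t)^{\alpha_0}\le C\eta^2N^{-1}\Theta$ of $\hat U$.

Put $D=B_t\cap\{x_n>\eta t\}$, which lies in $\Omega$. For $x\in D$ we have $(h(\ell)+L')(\hat U-w')=L'\hat U$ in $B_{\eta t}(x)$. Since $h(\eta t)\le\eta^{-2}h(t)$, Lemma~\ref{lem:exit} gives
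\[
-C\omega h(t)\Theta\le h(\ell)(\hat U-w')\le q+C\omega h(t)\Theta\qquad\text{in }D.
\]
Both kernels satisfy \eqref{regular}. Thus, by \eqref{param},
\[
h(\ell)|w-w'|\le Ch(t)(t/\ell)^2\ell^{-\delta}N^2\Theta\le C\omega h(t)\Theta\qquad\text{in }B_t.
\]
As $Lw=h(\ell)(\hat U-w)$, we conclude that
\begin{equation}\label{Lw}
-C\omega h(t)\Theta\le Lw\le q+C\omega h(t)\Theta\qquad\text{in }D.
\end{equation}

\textbf{Step 3. The values outside $D$.} We claim that $|\hat v-\hat U|\le C\omega\Theta$ outside $D$. In $B_{2Nt}$, the functions $g$ and $U$ differ only where $x_n\le\eta t$, by \eqref{param}. There $\hat U\le C\omega\Theta$ by \eqref{Uhol}. This proves the claim outside $\Omega\cap B_t$.

It remains to bound $\hat v(x)$ for $x\in B_t$ with $|x_n|\le\eta t$. Let $B$ be the ball of radius $\sqrt\eta\,t$ centered at $(x',-\eta t)$. On $B\setminus(\Omega\cap B_t)$ we have $\hat v\le\hat U\le k:=CN^2\eta^{\alpha_0/2}\Theta$. Hence $L(\hat v-k)^+\le Ch(t)\Theta$ in $B$, and $(\hat v-k)^+$ vanishes on the lower half of $B$. Lemma~\ref{lem:dg}(c) gives $\hat v(x)\le CN^2\eta^{\alpha_0/2}\Theta\le C\omega\Theta$, as claimed.

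We now apply Lemma~\ref{lem:dg}(d) to $\pm(\hat v-w)$ in $D$. By \eqref{Lw} and $q=h(t)\psi(t)^2$,
\[
-C\omega\Theta-C\psi(t)^2\le\hat v-w\le C\omega\Theta.
\]
In $B_t$ we have $\hat v=v_t$ and $|w-g|\le C\omega\Theta$. Outside $B_t$ we have $v_t=g$.
\end{proof}

\subsection{The upper and lower bounds}
\begin{proof}[Proof of Theorem~\ref{thm:bdry}]
Let $K$ be regular above $r\ge r_*$. For $t\in[r,R_0]$, let $m(t)$ be the least constant such that
\begin{equation}\label{defm}
\sup_{B_r}u\le m(t)\frac{V(r)}{V(t)}\bigl(\|u\|_\infty+F\bigr)
\end{equation}
for all $F\ge0$ and all $u\ge0$ that vanish in $B_t\setminus\Omega$ and satisfy $Lu\le Fh(t)$ in $B_t$. Clearly $m(t)\le t/r$. Part (i) follows from $m(R_0)\le C$, applied to $u^+$ and $u^-$.

We use small parameters $\theta$, $\epsilon$ and $\theta_0$, chosen in this order, and $r_*$ is chosen last. For $R\le\theta_0R_0$ with $\theta R\ge2r$, we let $T$ be the number of the form $2^jr$ in $(\theta R/2,\theta R]$. Sums over $t$ run over $r,2r,\dots,T$. We have
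\[
\sum_t\omega(t)\le\epsilon_0:=C(r_*^{-\delta'}+\theta_0^{\delta'})\le1,\qquad\theta/2\le\psi(T)\le C\theta^{\beta/2}.
\]

\textbf{Step 1. The upper bound.} Let $m$ be the supremum of $m(t)$ over $r\le t\le\theta_0R_0$. It suffices to bound $m$. Fix $R\in[r,\theta_0R_0]$. If $\theta R<2r$, then $m(R)\le2/\theta$. Otherwise, Theorem~\ref{thm:hom}, Proposition~\ref{prop:ann} and Markov's inequality provide a realization $K'$ of $\widetilde K$ that is regular above $r$ and satisfies
\[
P(r)\le C,\qquad\sum_t\omega(t)P(t)\le C\epsilon_0.
\]

The difference $v_{2t}-v_t$ is a solution in $\Omega\cap B_t$ and vanishes outside $\Omega$. Outside $\Omega\cap B_t$ it equals $v_{2t}-g$. By Lemma~\ref{lem:comp} and the maximum principle, it is at most $C\omega(2t)P(2t)\psi(2t)$ everywhere. By \eqref{defm}, it is therefore at most $Cm\,\omega(2t)P(2t)\psi(r)$ in $B_r$. We sum over $t<T$ and use $v_r\le C\psi(r)$ in $B_r$. This gives
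\begin{equation}\label{vT}
v_T\le C(1+\epsilon_0m)\psi(r)\qquad\text{in }B_r.
\end{equation}

Now let $u$ be as in \eqref{defm} with $t=R$ and $\|u\|_\infty+F=1$. By Lemma~\ref{lem:dg}(c), there is $\epsilon'=\epsilon'(\epsilon)>0$ such that $u\le\epsilon$ in $B_{R/2}\cap\{x_n\le\epsilon'R\}$, provided $\theta_0$ is so small that $2\phi(R)\le\epsilon'R$. On the rest of $B_{R/2}$ we have $g=U\ge c_\epsilon$, with $c_\epsilon>0$ independent of $\theta_0$ and $r_*$. Indeed, Lemma~\ref{lem:exit} applied to $1-U$ shows that $U\ge\frac12$ where $x_n\ge CR$, and chaining does the rest.

Consider $z=u1_{B_{R/2}}-v_T/c_\epsilon$. It satisfies
\begin{equation}\label{z}
\begin{gathered}
z\le0\ \text{ outside }\Omega,\qquad z\le\epsilon\ \text{ outside }\Omega\cap B_T,\\
Lz\le C\psi(T)^2h(T)\ \text{ in }\Omega\cap B_T.
\end{gathered}
\end{equation}
By Lemma~\ref{lem:dg}(d), $z\le\epsilon+C\psi(T)^2$. Applying \eqref{defm} to $z^+$, we get
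\begin{equation}\label{zbound}
\sup_{B_r}z\le m(T)\Bigl(\frac\epsilon{\psi(T)}+C\psi(T)\Bigr)\psi(r).
\end{equation}
We choose $\theta$ and then $\epsilon$ so that the bracket is at most $\frac14$. Together with \eqref{vT}, this yields
\[
m(R)\le\frac m4+\frac C{c_\epsilon}(1+\epsilon_0m).
\]
Finally, we choose $\theta_0$ and $r_*$ so that $C\epsilon_0/c_\epsilon\le\frac14$. Taking the supremum over $R$ gives $m\le C$, and (i) follows. The argument applies to any kernel that is regular above $r$.

\textbf{Step 2. Choice of a barrier from below.} We now know that $m(t)\le C$ for all $t\in[r,R_0]$. For (ii) we choose the parameters anew and take $R=\theta_0R_0$. If $\theta R<2r$, then (ii) follows by chaining, so we assume $\theta R\ge2r$.

Let $\X'$ be the scale for $\widetilde K$ in part (i). Applying (i) in the half-space gives $\sup_{B_t}U\le C\psi(\max\{t,\X'\})$ for all $t>0$. Hence
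\[
\E\Bigl[\sup_{B_r}U^2\,;\,\X'>r\Bigr]\le C\psi(r)^2\,\E\bigl[(\X'/r)^2\,;\,\X'>r\bigr].
\]
If $r_*$ is large, this is less than half of the lower bound in Proposition~\ref{prop:ann}. Thus there is a realization $K'$ of $\widetilde K$ with $\X'\le r$ and $\sup_{B_r}U\ge c\,\psi(r)$. For this realization, $P(t)\le C$ for all $t\ge r$.

By the H\"older estimate, $U\ge c_0\psi(r)$ on a ball $B'\subset B_r$ of radius $cr$ at distance at least $cr$ from $\partial H$. The constants here do not depend on the parameters. If $\theta_0$ is small, then $g=U$ on $B'$. We repeat the summation that led to \eqref{vT}, now with the lower bound in Lemma~\ref{lem:comp}. Since $\sum_t\psi(t)\le C\psi(T)$, we obtain
\begin{equation}\label{vTlow}
v_T\ge g-C\bigl(\epsilon_0+\psi(T)\bigr)\psi(r)\qquad\text{in }B_r.
\end{equation}

\textbf{Step 3. The lower bound.} Let $u$ be as in (ii), with $u\ge1$ on $D_{R_0}$. By Lemma~\ref{lem:dg}(c), we have $g\le U\le\epsilon$ where $x_n\le\epsilon'R$, for some $\epsilon'=\epsilon'(\epsilon)$. If $2\phi(R)\le\epsilon'R$, then chaining gives $u\ge c_1$ on the rest of $B_{R/2}$, where $c_1=c_1(\epsilon,\theta_0)>0$.

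Therefore $z=v_T1_{B_{R/2}}-u/c_1$ satisfies \eqref{z}, and hence \eqref{zbound}. Combining this with \eqref{vTlow}, we find
\[
\frac u{c_1}\ge\Bigl(c_0-C\epsilon_0-C\psi(T)-\frac{C\epsilon}{\psi(T)}\Bigr)\psi(r)\qquad\text{on }B'.
\]
We choose $\theta$, then $\epsilon$, and then $\theta_0$ and $r_*$, so that the bracket is at least $c_0/2$. Chaining from $B'$ to $D_r$ and using $\psi(r)\ge V(r)/V(R_0)$ completes the proof.
\end{proof}

\section{Green function estimates and optimality}

We first deduce the Green function bounds. Let $\nu$ be given by \eqref{frac}, let $n\ge3$ and write $G=G_\eps$. By \cite[Section~1]{KKL23}, for every kernel the function $G$ is symmetric and satisfies
\begin{equation}\label{kkl}
G(x,y)\le C|x-y|^{2s-n},\qquad G(x,y)\ge c|x-y|^{2s-n}\ \text{ if }|x-y|\le d(y)/2,
\end{equation}
with constants depending only on $n,s_0,\Lambda$. As usual, $G(\cdot,y)$ is a solution in $\Omega$ away from $y$, and its truncations from above are supersolutions in $\Omega$.

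\begin{proof}[Proof of Corollary~\ref{cor:green}]
Let $\rho=c|x-y|$, with $c\le\frac18$ so small that $\Omega$ is flat in the ball of radius $\rho$ around each boundary point. We use Theorem~\ref{thm:bdry} after scaling by $\eps$.

Suppose that $d(x)\le\rho/2$. The function $G(\cdot,y)1_{B_{2\rho}(\bar x)}$ is bounded by $C\rho^{2s-n}$. By \eqref{kkl}, it solves an equation in $\Omega\cap B_\rho(\bar x)$ whose right-hand side is at most $C\rho^{-n}$. Part (i) with $r=2d(x)$ gives
\[
G(x,y)\le Cd(x)^s|x-y|^{s-n}.
\]
For $d(x)>\rho/2$ this follows from \eqref{kkl}, so it holds for all $y\in\Omega$. If also $d(y)\le\rho/2$, we repeat the argument for $G(x,\cdot)$ at $\bar y$, using this bound in place of \eqref{kkl}. This produces the factor $(d(y)/\rho)^s$. By symmetry, the upper bound follows in all cases.

For the lower bound, let $B^x$ be the ball $D_\rho$ based at $\bar x$ if $d(x)\le\rho/2$, and let $B^x=B_{\rho/8}(x)$ otherwise. Define $B^y$ in the same way. These balls can be joined in $\Omega$ by a bounded number of balls of radius $c\rho$. By \eqref{kkl} and chaining, $G\ge c\rho^{2s-n}$ on $B^x\times B^y$. Since $x$ is the center of the ball $D_{2d(x)}$ based at $\bar x$, part (ii) gives
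\[
G(x,y')\ge c\min\{d(x)/\rho,1\}^s\rho^{2s-n}\qquad\text{for all }y'\in B^y.
\]
A second application of (ii), in the variable $y$, completes the proof.
\end{proof}

Finally, we show that the exponent in \eqref{tail} cannot exceed $n$.

\begin{proposition}\label{prop:sharp}
Let $\nu(z)=|z|^{-n-2s}$ with $s\in(0,1)$. There is a random kernel satisfying {\rm(P1)} and {\rm(P2)} with the following property. If Theorem~\ref{thm:bdry}(i) holds above a random scale $\X$ with a deterministic constant, then $\PP[\X>t]\ge\exp(-Ct^n)$ for all $t\ge1$.
\end{proposition}

\begin{proof}
Let $H=\{x_n>0\}$ and $u_p=(x_n)_+^p$. By homogeneity, $L_1u_p=c(p)x_n^{p-2s}$ in $H$, where $L_1$ has the kernel $K\equiv1$. The function $c(p)$ is continuous, and it is classical that $c(s)=0$. For $0<p<s$ we have $c(p)>0$, because $u_p$ is a strictly concave function of $u_s$. Write $\int_{\R^n\setminus H}\nu(x-y)\,dy=c_*x_n^{-2s}$. Choose $p<s$ so close to $s$ that $\kappa:=1-c(p)/c_*$ lies in $(0,1)$ and $u_p\in H^s_{\rm loc}$.

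If $a=1$ in $H$ and $a=\kappa$ outside $H$, then $u_p$ is a solution in $H$ for the kernel $a(x)a(y)$. Now let $a$ take the values $1$ and $\kappa$ on the unit cubes independently, with equal probability, and put $K(x,y)=a(x)a(y)$. For $R\ge1$, the function $a$ has the above form in $B_{2R}$ with probability at least $\exp(-CR^n)$.

On this event, $u=R^{-p}u_p1_{B_{2R}}$ satisfies $|Lu|\le Ch(R)$ in $H\cap B_R$, and $\sup_{B_r}u=(r/R)^p$. This contradicts (i) for $r=cR$ with a small constant $c$. Hence $\X>cR$ on this event.
\end{proof}

\appendix
\section{Auxiliary estimates}\label{sec:app}

\begin{proof}[Proof of Lemma~\ref{lem:poin}]
Choose $\lambda$ with $\Lambda\lambda^{-\beta}\le\frac12$. Then
\[
h(r/\lambda)\le\frac{\lambda^2}{r^2}\int_{B_r}|z|^2\nu+h(r)\le\frac{\lambda^2}{r^2}\int_{B_r}|z|^2\nu+\frac12h(r/\lambda),
\]
and so $\int_{B_r}|z|^2\nu\ge cr^2h(r)$. By monotonicity, $\nu1_{B_r}$ is a superposition of the functions $1_{B_\rho}$ with $\rho\le r$. Put $g_\rho^2=\rho^{-2}\fint_{B_\rho}|\Delta_zu|^2dz$. It follows that there is a probability measure $\mu$ on $(0,r]$ with
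\[
\Gamma_r(u)\ge cr^2h(r)\int g_\rho^2\,\mu(d\rho).
\]

Given $\rho$, we split each increment $y\in B_{2r}$ into $\lceil2r/\rho\rceil$ equal steps. These steps fill a ball of radius between $2\rho/3$ and $\rho$. Therefore
\[
\fint_{B_r}|u-(u)_{B_r}|^p\le C\fint_{B_r}\fint_{B_{2r}}|\Delta_yu(x)|^p\,dy\,dx\le Cr^p\fint_{B_{3r}}g_\rho^p.
\]
We integrate with respect to $\mu$ and use Jensen's inequality.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:dg}]
We normalize $r=1=h(1)$.

(a) Let $k_j=\epsilon(1-2^{-j})$, $r_j=1+2^{-j}$, $w_j=(w-k_j)^+$ and $S_j=\{w>k_j\}\cap B_{r_j}$. Let $\eta$ be a cutoff between $B_{r_{j+1}}$ and $B_{r_j}$. Since $Lw_j\le1$ and $0\le w_j\le1$, the identity \eqref{cacc} gives $\cE(\eta w_j)\le C4^j|S_j|$.

The function $\eta w_j$ vanishes on half of every ball of volume $2|S_j|$. Covering $\R^n$ by such balls and using Lemma~\ref{lem:poin} and \eqref{scaling}, we get $\|\eta w_j\|_2^2\le C|S_j|^{\beta/n}\cE(\eta w_j)$. Hence
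\[
|S_{j+1}|\le C\epsilon^{-2}16^j|S_j|^{1+\beta/n},
\]
and $|S_j|\to0$ if $\mu$ is small.

(b) For $a,b>0$ and $\xi,\xi'\in\R$ we have
\[
(a-b)\Bigl(\frac{\xi^2}a-\frac{\xi'^2}b\Bigr)=(\xi-\xi')^2-\frac{(\xi b-\xi'a)^2}{ab},\qquad\frac{(a-b)^2}{ab}\ge\Bigl(\log\frac ab\Bigr)^2.
\]
We test with $\eta^2/(u+\kappa)$, where $\eta$ is a cutoff between $B_8$ and $B_9$. This gives $\int_{B_6}\Gamma_2(\log(u+\kappa))\le C$. The function $\log^+(1/(u+\kappa))$ vanishes where $u\ge1$, so by Lemma~\ref{lem:poin} its norm in $L^2(B_2)$ is at most $C_\mu$. Thus $|\{u<\kappa\}\cap B_2|\le C_\mu|\log2\kappa|^{-2}$. For small $\kappa$, part (a) applies to $1-u/\kappa$ with $\epsilon=\frac12$.

(c) Let $\kappa\le1$ be given by (b) for $\mu=\frac12$, let $\tau=1-\kappa/4$, and let $\theta$ be small. We may assume $\osc_{\R^n}u\le1$. Suppose that $\osc_{B_{\theta^j}}u\le\tau^j$ for $j\le k$. Let $\bar u$ be the truncation of $u$ to an interval $[b,b+\tau^k]$ that contains its values on $B_{\theta^k}$. In $B_{10\theta^{k+1}}$,
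\[
|L\bar u|\le1+C\sum_{j<k}\tau^jh(\theta^{j+1})\le C\theta^\beta\tau^kh(\theta^{k+1}).
\]
One of the functions $2\tau^{-k}(\bar u-b)$ and $2\tau^{-k}(b+\tau^k-\bar u)$ is at least $1$ on half of $B_{2\theta^{k+1}}$. By (b), $\osc_{B_{\theta^{k+1}}}u\le\tau^{k+1}$. This gives the interior estimate.

For $w$ the same induction works with $b=0$. The second alternative always holds, and it uses only the upper bound on $Lw$. For the last assertion, apply the estimate for $w$ to $u^\pm$ at the boundary point $\bar x$ nearest to $x$. Then apply the interior estimate in the ball of radius $|x-\bar x|$ around $x$. The tails in \eqref{trunc} converge because $\alpha_0<\beta$.

(d) We have $Lu^+\le F$ in $\R^n$. Let $m=\sup u^+$ and suppose that $\kappa m>F$, with $\kappa$ as in (c). Then (b) applies to $1-u^+/m$, which equals $1$ outside $B_1$. It gives $m\le(1-\kappa/2)m$, a contradiction.
\end{proof}

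\begin{proof}[Proof of Lemma~\ref{lem:meyers}]
Let $u=J_1f$, so that $|u|\le1$ and $|L_Ku|\le2$ for some kernel $K$. By \eqref{cacc}, the integrals of $\Gamma(u)$ over unit balls are bounded. Consider a ball of radius $r\le1$, which we center at the origin. Put
\[
w=u-(u)_{B_{20r}},\qquad T=\sup_{x\in B_{2r}}\int_{|y|>10r}w(y)^2\nu(x-y)\,dy.
\]
Using \eqref{cacc} with a cutoff between $B_{3r/2}$ and $B_{2r}$, and bounding the jumps longer than $r/2$ directly, we obtain
\[
\fint_{B_r}\Gamma(u)\le C\Bigl(1+h(r)\fint_{B_{10r}}w^2+T\Bigr).
\]

Cover $\R^n$ by finitely many cones of half-angle $\pi/6$ with unit axes $e_j$. Let $y$ lie in the $j$-th cone with $|y|>10r$. For $x\in B_{2r}$ and $x'\in B_r(8re_j)$ we have $r\le|x'-y|\le|x-y|$. Since $\nu$ is radially nonincreasing, this cone contributes at most $2\Gamma(u)(x')+2h(r)w(x')^2$ to $T$. We take square roots and average over $x'$, which gives
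\[
T^{1/2}\le C\fint_{B_{20r}}\bigl(\Gamma(u)^{1/2}+h(r)^{1/2}|w|\bigr).
\]
Next, Lemma~\ref{lem:poin} on balls of radius $\epsilon r$ gives
\[
h(r)\fint_{B_{10r}}w^2\le C\epsilon^\beta\fint_{B_{20r}}\Gamma(u)+C_\epsilon h(r)\Bigl(\fint_{B_{20r}}|w|\Bigr)^2.
\]
The same lemma with exponent $1$ gives $h(r)^{1/2}\fint_{B_{20r}}|w|\le C\fint_{B_{60r}}\Gamma(u)^{1/2}$. Altogether,
\[
\fint_{B_r}\Gamma(u)\le C\epsilon^\beta\fint_{B_{60r}}\Gamma(u)+C_\epsilon\Bigl(\fint_{B_{60r}}\Gamma(u)^{1/2}\Bigr)^2+C.
\]
For small $\epsilon$, this reverse H\"older inequality implies the claim by Gehring's lemma \cite[Chapter~V, Proposition~1.1]{Gia83}.
\end{proof}

\end{document}
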